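\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Spinning Voronoi diagrams]{Spinning Voronoi Diagrams and Positive Solutions to the Hyperbolic Gluing Equations for Closed 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, orientable, hyperbolic $3$--manifold with a sufficiently large Margulis number has a positive spun triangulation, with dihedral angles bounded below by a universal constant. For these manifolds, the maximal volume solution of Luo, Tillmann and Yang can thus be replaced by one whose tetrahedra tile the complement of a geodesic link. The proof applies Thurston's spinning construction to the Voronoi diagram of a sparse forest, which is found using the Lov\'asz local lemma. The result covers all closed, orientable, hyperbolic $3$--manifolds which have large systole or are arithmetic with trace field of large degree.
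\end{abstract}

\maketitle

\section{Introduction}

Thurston's hyperbolic gluing equations \cite{Th1} express the condition that ideal hyperbolic tetrahedra fit together around the edges of a triangulated, oriented $3$--manifold. Each tetrahedron $\sigma$ has a shape $z_\sigma\in\CC\setminus\{0,1\}$, its three pairs of opposite edges carry the numbers $z_\sigma$, $1/(1-z_\sigma)$ and $1-1/z_\sigma$, and the numbers around each edge must have product one. The tetrahedron is \emph{positive} if $\operatorname{Im}z_\sigma>0$. The volume $\vol(Z)$ of a solution $Z=(z_\sigma)$ is the sum of the signed volumes $\vol(z_\sigma)$.

Let $M=\HH/\Gamma$ be a closed, oriented, hyperbolic $3$--manifold. Luo, Tillmann and Yang \cite[Theorem 1.1]{LTY} proved that every triangulation of $M$ with essential edges (no edge is a null-homotopic loop) has a solution with $\vol(Z)=\vol(M)$, and that the holonomy of such a solution is discrete and faithful. They also showed that its tetrahedra are never all positive \cite[Proposition 4.2]{LTY}. So the hyperbolic structure is recovered from the holonomy, and the tetrahedra themselves do not decompose $M$.

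To obtain a decomposition, one replaces the vertices by closed geodesics. A \emph{positive spun triangulation} of $M$ consists of a finite union $L$ of disjoint simple closed geodesics and a decomposition of $M\setminus L$ into finitely many positive ideal hyperbolic tetrahedra, glued isometrically along their faces, whose ideal vertices spiral towards $L$. The shapes then form a positive solution of volume $\vol(M)$ on an ideal triangulation of $M\setminus L$, and $M$ is the metric completion of the union of the tetrahedra.

Recall that $R$ is a \emph{Margulis number} for $M$ if any two elements of $\Gamma$ which move a common point of $\HH$ less than $R$ commute. This holds if the systole of $M$ is at least $R$, but it also allows arbitrarily short geodesics. Our main result is the following.

\begin{theorem}\label{thm:main}
There are constants $R>0$ and $\theta_0>0$ such that every closed, oriented, hyperbolic $3$--manifold with Margulis number $R$ has a positive spun triangulation in which all dihedral angles are at least $\theta_0$.
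\end{theorem}

In particular, the shapes lie in a fixed compact subset of the upper half plane, the edge degrees are uniformly bounded, and the number of tetrahedra is at most a universal multiple of $\vol(M)$.

For cusped manifolds, positive ideal triangulations were found in finite covers by Luo, Schleimer and Tillmann \cite{LST}, and recently in general by Ge \cite{Ge}. Both arguments subdivide the decomposition of Epstein and Penner \cite{EP}. With Thurston's Dehn filling theorem, Ge's result gives positive spun triangulations of all sufficiently long fillings of a fixed cusped manifold. Further examples have been certified by computer \cite{HIKMOT}. In the other direction, Futer, Purcell and Schleimer \cite{FPS} found closed manifolds with a simple closed geodesic about which there is no positive spun triangulation. We know of no earlier existence theorem for manifolds of large systole. Theorem~\ref{thm:main} needs no covering space, no bound on volume and no assumption on homology.

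\begin{corollary}\label{cor}
There is a constant $d_0$ such that the conclusion of Theorem~\ref{thm:main} holds for the following closed, oriented, hyperbolic $3$--manifolds:
\begin{enumerate}
\item those with systole at least $R$, and hence all but finitely many members of any tower of regular finite covers whose groups have trivial intersection;
\item the arithmetic ones whose invariant trace field has degree at least $d_0$.
\end{enumerate}
\end{corollary}

As an application, the cancellation in the solutions of \cite{LTY} can be made arbitrarily small.

\begin{theorem}\label{thm:app}
Let $M$ be as in Theorem~\ref{thm:main}. Then $M$ has a triangulation with essential edges on which, for every $\varepsilon>0$, the gluing equations have a solution $Z$ with
\[
\vol(Z)=\vol(M)\qquad\text{and}\qquad \sum_\sigma|\vol(z_\sigma)|<\vol(M)+\varepsilon .
\]
\end{theorem}

Some hypothesis in Theorem~\ref{thm:main} is probably needed, since the census manifold Vol3 is conjectured to have no positive spun triangulation about any geodesic (see \cite{FPS}). We do not settle whether all but finitely many closed manifolds have one. The link we construct may have several components.

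The idea of the proof is to fill $M$ with a sparse forest whose branches are nearly geodesic and flow into closed curves. In $\HH$, each tree has a forward end-point at infinity, and each point where the Voronoi regions of four trees meet gives an ideal tetrahedron. Since the trees are very far from this point, the tetrahedron is positive unless the four directions to them are almost coplanar. We choose the forest so that such points are isolated, and then remove them by small changes to the distance functions. The last step adapts the sliver exudation of Cheng, Dey, Edelsbrunner, Facello and Teng \cite{CDEFT}; for slivers among compact hyperbolic simplices, see Breslin \cite{Br}. The principle that sparse points of $\HH$ behave like ideal points underlies the ideal Poisson--Voronoi tessellations of \cite{DCELU}.

Section~\ref{sec:orient} contains elementary estimates in hyperbolic geometry. Section~\ref{sec:spin} gives a criterion for the spinning construction to produce a positive spun triangulation. The forest is built in Section~\ref{sec:sites}, and the proofs are completed in Section~\ref{sec:proofs}. Throughout, $C$ and the constants implied by $O(\cdot)$ are absolute, and may change from line to line.

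\section{The orientation of hyperbolic tetrahedra}\label{sec:orient}

\subsection{The Klein model centred at a point}

We use the hyperboloid model, in which points at infinity are represented by future null vectors. For $x\in\HH$ and $z\in\HH\cup S^2_\infty$, define $\kappa_x(z)\in T_x\HH$ by
\[
\frac{z}{-\langle x,z\rangle}=x+\kappa_x(z).
\]
This vector points towards $z$ and has length $\tanh d(x,z)$. The gradient of $\log(-\langle\,\cdot\,,z\rangle)$ at $x$ is $-\kappa_x(z)$; for $z\in\HH$ this function is $\log\cosh d(\,\cdot\,,z)$. Put
\[
\Delta_x(z_0,\dots,z_3)=\det\big(\kappa_x(z_i)-\kappa_x(z_0)\big)_{i=1,2,3}
=\frac{\det(z_0,\dots,z_3)}{\prod_i(-\langle x,z_i\rangle)} .
\]
The first expression is a Lipschitz function of the vectors $\kappa_x(z_i)$. The second shows that the sign of $\Delta_x$, which is the orientation of the tetrahedron, is independent of $x$, and that
\begin{equation}\label{eq:base}
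|\Delta_y|\le e^{4d(x,y)}|\Delta_x| .
\end{equation}

\begin{lemma}\label{lem:trig}
The following hold in $\HH$.
\begin{enumerate}
\item If two sides of a triangle have lengths $a,a'$ and meet at an angle $\alpha$, then the third has length at least $a+a'-2\log(1/\alpha)-C$.
\item A convex set at distance $r$ from $x$ subtends an angle at most $Ce^{-r}$ at $x$.
\item Let $X_0,X_1$ be sets at distance at least $h$ from $y$, such that the angle at $y$ between a point of $X_0$ and a point of $X_1$ is always at least $\theta$. Then every point within $r$ of both sets is within $r-h+2\log(1/\theta)+C$ of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the cosine rule, the third side $c$ satisfies $\cosh c\ge\cosh(a+a')\sin^2(\alpha/2)$. This gives (1). The set in (2) lies in a half-space at distance $r$ from $x$, whose visual radius is $\arcsin(1/\cosh r)$. In (3), any given point makes an angle at least $\theta/2$ at $y$ with all of $X_0$ or with all of $X_1$, so (1) applies.
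\end{proof}

\subsection{Nearly flat quadruples}

For points $\xi_0,\dots,\xi_3$ of the unit sphere, put $\delta(\xi)=|\det(\xi_i-\xi_0)_{i=1,2,3}|$. Distances between such points are Euclidean.

\begin{lemma}\label{lem:sphere}
Let $\epsilon>0$ and $0<\theta\le1$.
\begin{enumerate}
\item Fix at most three of the $\xi_i$, pairwise at least $\theta$ apart. The set of choices of the others with $\delta(\xi)\le\epsilon$ has measure at most $C\epsilon\theta^{-3}$.
\item Fix $\xi_0$. The set of $(\xi_1,\xi_2,\xi_3)$ for which $\delta(\xi)\le\epsilon$ and two of the four points are within $\theta$ of each other has measure at most $C\epsilon\theta^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_{ij}=|\xi_i-\xi_j|$. The triangle $\xi_0\xi_1\xi_2$ has circumradius at most $1$, so its area is at least $a_{01}a_{02}a_{12}/4$. Hence $\delta\le\epsilon$ confines $\xi_3$ to a slab of width $C\epsilon/(a_{01}a_{02}a_{12})$, and a slab meets the sphere in area at most $2\pi$ times its width. Since $\max(a_{02},a_{12})\ge a_{01}/2$, we have
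\[
a_{02}a_{12}\ge (a_{01}/2)^{1/2}\min(a_{02},a_{12})^{3/2}.
\]
So integration over $\xi_2$ gives at most $C\epsilon a_{01}^{-3/2}$. Integration over $\xi_1$ then gives at most $C\epsilon$, or $C\epsilon\theta^{1/2}$ if we require $a_{01}\le\theta$. This proves (1), and (2) for the pair $\xi_0,\xi_1$. The other pairs follow by symmetry, since by rotation invariance it does not matter which point is fixed.
\end{proof}

The next lemma is a hyperbolic form of the Blaschke--Petkantschin formula (cf.\ \cite{SW}).

\begin{lemma}\label{lem:BP}
Fix $z_0\in\HH$. For $x\ne z_0$ write $z_0=\exp_x(h\xi_0)$, where $h=d(x,z_0)$. Given unit vectors $\xi_1,\xi_2,\xi_3$ at $x$, put $z_i=\exp_x(h\xi_i)$. Then the map $(x,\xi_1,\xi_2,\xi_3)\mapsto(z_1,z_2,z_3)$ has absolute Jacobian $\delta(\xi)\sinh^6h$.
\end{lemma}

\begin{proof}
Varying $\xi_i$ moves only $z_i$, along the sphere of radius $h$ about $x$, and multiplies area by $\sinh^2h$. A variation $\dot x$ gives $\dot h=-\xi_0\cdot\dot x$, and so moves $z_i$ by $(\xi_i-\xi_0)\cdot\dot x$ in the direction normal to this sphere. The derivative is thus block triangular with the stated determinant.
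\end{proof}

\section{Spinning a Voronoi diagram}\label{sec:spin}

Suppose that $\Gamma$ acts on a set whose elements are termed \emph{sites}. Each site $\tau$ has an \emph{end} $u_\tau\in S^2_\infty$ and a set of \emph{marked points} in $\HH$, both depending equivariantly on $\tau$. Marked points of different sites are regarded as different, and we assume that there are finitely many orbits of marked points. For a marked point $v$ of $\tau$, write $u_v=u_\tau$.

Suppose also that each marked point $v$ has a smooth function $f_v$ on $\HH$, such that $f_{\gamma v}\circ\gamma=f_v$ and $f_v-d(\,\cdot\,,v)$ is bounded. Then $f=\min_vf_v$ is locally a minimum of finitely many functions. We call $v$ \emph{active} at $x$ if $f_v(x)=f(x)$. A \emph{junction} is a point $x$ together with active points $v_0,\dots,v_3$ from four different sites. It is \emph{$c$--good} if
\[
|\Delta_x(u_{v_0},\dots,u_{v_3})|>c\qquad\text{and}\qquad J\cdot\Delta_x(u_{v_0},\dots,u_{v_3})>0,
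\]
where $J=\det\big(\nabla f_{v_0}(x)-\nabla f_{v_i}(x)\big)_{i=1,2,3}$. This does not depend on the order of the $v_i$.

\begin{proposition}\label{pro:spin}
Let $c>0$. If every junction is $c$--good, then $M$ has a positive spun triangulation whose dihedral angles are bounded below by a positive number depending only on $c$.
\end{proposition}

\begin{proof}
\emph{General position.} As $M$ is compact, the hypothesis persists under small equivariant $C^1$ perturbations. Cover $M$ by finitely many embedded balls and lift a bump function for each. For each lifted ball and each $v$ which is nearly active on it, add a multiple of the bump function to $f_v$, and extend equivariantly. These parameters vary the values of the nearly active functions at any point independently. By Sard's theorem, we may therefore assume that whenever $v_0,\dots,v_k$ are active at a point, the functions $f_{v_0}-f_{v_i}$, $1\le i\le k$, have independent gradients there. The points with at least three active functions then form a $4$--valent graph, finite modulo $\Gamma$, possibly together with components without vertices. Its vertices are the points with four active functions.

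\emph{Spinning.} This step follows \cite{Th2,LTY}. For small $\epsilon>0$ put $\varphi_v=\max(0,f+\epsilon-f_v)$. At most four of these functions are non-zero at any point, and the set where four are non-zero consists of one small neighbourhood of each vertex of the graph. In the coordinates $f_{v_0}-f_{v_i}=\varphi_{v_i}-\varphi_{v_0}$, one sees that $[\varphi_{v_0}:\dots:\varphi_{v_3}]$ maps this neighbourhood homeomorphically onto the open standard simplex, with degree $\sgn J$.

Let $v(s)$ be the point at distance $s$ from $v$ on the ray to $u_v$, and let $\Phi_s(x)$ be the radial projection of $\sum_v\varphi_v(x)v(s)$ to the hyperboloid. The map $\Phi_s$ is equivariant, so it is at bounded distance from the identity and has degree one. It maps the neighbourhood of a vertex $x$ to the straight simplex $\sigma_x(s)$ spanned by the $v_i(s)$, and maps everything else to a null set. Hence
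\[
\sum_x\sgn(J)\,\sgn\Delta_x\big(v_0(s),\dots,v_3(s)\big)\,\mathbf 1_{\sigma_x(s)}=1\quad\text{almost everywhere.}
\]
Let $s\to\infty$. In the Klein model $\sigma_x(s)$ converges to the convex hull $\sigma_x$ of the $u_{v_i}$, which is a null set unless $x$ is a junction. Moreover $\sigma_x(s)$ stays in the convex hull of the eight points $v_i,u_{v_i}$, which has finite volume. So each term converges in $L^1$. There are finitely many orbits of terms and the junctions are good, whence
\begin{equation}\label{eq:tile}
\sum_{\text{junctions }x}\mathbf 1_{\sigma_x}=1\quad\text{almost everywhere.}
\end{equation}
The quadruples on the unit sphere with $\delta\ge c$ form a compact set of non-flat ideal tetrahedra. This gives the bound on the dihedral angles of the $\sigma_x$.

\emph{Faces and edges.} Keep the edges of the graph whose three active points lie in different sites. At a junction all four edges are kept, and they carry four different triples of sites. At any other vertex, either no edge is kept, or two are kept and carry the same triple. So an edge leaving a junction $x$ continues to another junction $x'$ with the same triple. This pairs a face of $\sigma_x$ with an equal face of $\sigma_{x'}$. By \eqref{eq:tile}, the two tetrahedra lie on opposite sides of it.

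Glue the tetrahedra, without their ideal vertices, by these pairings to get a space $\widetilde N$. Successive tetrahedra around an edge turn in the same direction, have disjoint interiors and have angles bounded below. They therefore close up with total angle $2\pi$. Thus $\widetilde N$ is a hyperbolic manifold and $\widetilde N\to\HH$ is a local isometry. It is injective, as otherwise an open set would be covered twice. We regard $\widetilde N$ as an open $\Gamma$--invariant subset of $\HH$.

\emph{Vertices.} Let $\Sigma$ be a component of the surface formed by the links of the ideal vertices, and place its vertex at $\infty$ in the upper half-space model. Vertical projection embeds $\Sigma$ as an open subset of $\CC$. The stabiliser of $\Sigma$ in $\Gamma$ acts properly and cocompactly on $\Sigma$, so it is non-trivial. It fixes $\infty$ and $M$ is closed, so we may assume that it is generated by $w\mapsto\lambda w$ with $|\lambda|>1$. Properness gives $0\notin\Sigma$. Now $\Sigma/\langle\lambda\rangle$ is open and compact in $\CC^*/\langle\lambda\rangle$, and so $\Sigma=\CC^*$.

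There are finitely many orbits of triangles in $\Sigma$. Hence the tetrahedra at this vertex cover a metric neighbourhood of the axis $(0,\infty)$, except for the axis itself. Infinitely many of them meet each neighbourhood of a point of the axis, so the axis is disjoint from $\widetilde N$. It follows that distinct axes arising in this way are disjoint, and that they project to a geodesic link $L$. The set $(\widetilde N/\Gamma)\cup L$ is open in $M$. It is also closed, since it contains the closure of the image of each of the finitely many tetrahedra. Hence $\widetilde N/\Gamma=M\setminus L$.
\end{proof}

\section{The sites}\label{sec:sites}

From now on $D$ is a sufficiently large integer, independent of $M$, and
\[
R=200D,\qquad b=D/1000,\qquad t=e^{-D/2}.
\]
We assume that $R$ is a Margulis number for $M$, and write $X\preceq Y$ if $X\le D^CY$. Let $m$ be $D^2e^{-2D}$ times the volume measure, so that a ball of radius $D$ has mass comparable to $D^2$. There will be two kinds of sites, tubes and trees.

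\subsection{The tubes}

For an axis of $\Gamma$, consider the set $T$ of points moved at most $100D$ by some non-trivial element of its stabiliser. If $T$ is non-empty, we call it a \emph{tube}. It is a closed metric neighbourhood of the axis, possibly of radius zero, and hence convex. There are finitely many orbits of tubes, and possibly none. Distinct tubes are at least $100D$ apart, since otherwise two non-commuting elements would move a point midway between them less than $R$.

No element of $\Gamma$ reverses an axis, so we can equivariantly choose an end-point $u_T$ of the axis of each tube. As marked points we equivariantly choose a subset of $T$ which is finite modulo the stabiliser and comes within $1$ of every point of $T$.

Let $\Omega$ be the set of points at distance at least $2D-b$ from all tubes. The ball of radius $50D$ about any point of $\Omega$ embeds in $M$.

\subsection{The forbidden configurations}

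\begin{definition}
Four points $z_0,\dots,z_3$ form a \emph{sliver} with centre $x$ and radius $h$ if $d(x,z_i)=h\le D$ for all $i$ and $|\Delta_x(z_0,\dots,z_3)|\le D^5e^{-h}$. The sliver is \emph{round} if $h\ge D-b$ and the unit vectors at $x$ towards the $z_i$ are pairwise at least $e^{-b}$ apart.
\end{definition}

The following tuples of points of $\Omega$ are termed \emph{forbidden}:
\begin{enumerate}
\item[(F1)] a sliver which is not round;
\item[(F2)] a round sliver whose centre is within $D+11b$ of a tube;
\item[(F3)] a round sliver with centre $x$, followed by $j\in\{1,2,3,4\}$ further points at distances in $[D-b,D+11b]$ from $x$, such that these $j$ points and some $4-j$ points of the sliver form a quadruple with $|\Delta_x|\le t$;
\item[(F4)] a triple $z_1,z_2,z_3$ for which there are a tube $T$ and a point $x$, within $D$ of $T$ and of each $z_i$, with $|\Delta_x(u_T,z_1,z_2,z_3)|\le t$.
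\end{enumerate}
The \emph{load} of a Borel set $\mathcal F$ of $k$--tuples is
\[
\sum_{i=1}^k\ \sup_p\ m^{k-1}\{\text{tuples in $\mathcal F$ whose $i$-th entry is $p$}\}.
\]
For a set of tuples of several lengths, we add the loads.

\begin{lemma}\label{lem:load}
The set of forbidden tuples has load $\preceq e^{-b/2}$.
\end{lemma}

This is proved in Section~\ref{sec:proofs}. For the set of all round slivers the same calculation only gives load $\preceq1$, which is why they will have to be removed by hand.

\subsection{A sparse set of points}

We use the lopsided local lemma of Erd\H{o}s and Spencer \cite{ES} in the following form (see \cite[Theorem 6.1]{MT}). Consider finitely many events, each of which prescribes the values of some of finitely many independent random variables. Write $A\sim B$ if $A$ and $B$ prescribe different values for some variable. If there are weights $w(A)\in(0,1)$ with $\Pr(A)\le w(A)\prod_{B\sim A}(1-w(B))$ for all $A$, then some outcome avoids all the events.

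\begin{lemma}\label{lem:select}
Let $\mathcal F$ be a Borel set of tuples in $\Omega/\Gamma$, of lengths at most $k$, with load less than $1/8$. Let $S_1,\dots,S_n\subset\Omega/\Gamma$ be Borel sets such that no point lies in more than $\Lambda\geq1$ of them, and $m(S_i)\ge4\log(2k\Lambda)$ for all $i$. Then some finite subset of $\Omega/\Gamma$ meets every $S_i$ and contains no tuple of distinct points from $\mathcal F$.
\end{lemma}

\begin{proof}
Choose $N$ independent uniform points of $\Omega/\Gamma$, called candidates, and put $\beta=m(\Omega/\Gamma)/N$. Let $n_i$ be the number of candidates in $S_i$, and let $B$ range over the tuples of distinct candidates which lie in $\mathcal F$. By the law of large numbers for $U$--statistics, for large $N$ we can fix the candidates so that $\beta\le1/4$ and
\[
\beta n_i\ge\tfrac34m(S_i),\qquad\sum_{B\text{ meets }S_i}\beta^{|B|}\le\tfrac18m(S_i)\qquad\text{for all }i.
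\]
Now keep each candidate independently with probability $\beta$. Let $A_i$ be the event that no candidate in $S_i$ is kept, and $E_B$ the event that all of $B$ is kept. The only conflicts are $A_i\sim E_B$ where $B$ meets $S_i$. Take $w(A_i)=1/(2k\Lambda)$ and $w(E_B)=2\beta^{|B|}$. The condition for $E_B$ holds because it has at most $k\Lambda$ conflicts. For $A_i$, using $1-w\ge e^{-2w}$ on $[0,1/2]$, we have
\[
w(A_i)\prod_{E_B\sim A_i}(1-w(E_B))\ge e^{-m(S_i)/4}\,e^{-m(S_i)/2}\ge(1-\beta)^{n_i}=\Pr(A_i).\qedhere
\]
\end{proof}

A \emph{bar} is a geodesic segment in $\Omega$ of positive length at most $D$. Its \emph{sample points} are the $D+1$ points dividing it into $D$ equal parts. A \emph{sector} at $x$ is the set of points whose distance from $x$ lies in $[D-3,D]$ and whose direction from $x$ makes an angle at most $1/2$ with a given vector.

\begin{proposition}\label{pro:P}
There is a $\Gamma$--invariant set $P\subset\Omega$ with finitely many orbits such that
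\begin{enumerate}
\item $P$ meets every sector contained in $\Omega$;
\item distinct points of $P$ are at least $D/2$ apart, and distinct bars $[p,q]$, $[p,q']$ with $p,q,q'\in P$ make an angle at least $D^{-3}$;
\item no forbidden tuple arises by taking one sample point from each of several bars whose end-points are distinct points of $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a set of tuples invariant under all isometries, each term in the definition of the load is the same, since any two points of $\HH$ are exchanged by an isometry. Disregarding $\Omega$, we see that the pairs violating (2) have load $\preceq e^{-D}$, and that the triples violating (2) have load at most $CD^4\cdot D^{-6}$.

Consider the map taking a pair of points at distance at most $D$ to the $j$-th sample point of the segment between them. Since the geodesic flow preserves the Liouville measure, this map pushes $m\times m$ forward to $m$ times the mass of a ball of radius $D$. Forbidden tuples have length at most $8$. So by Lemma~\ref{lem:load}, the tuples of end-points violating (3) have load $\preceq e^{-b/2}$.

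All these tuples lie in $\Omega$, have length at most $16$ and have diameter less than $5D$. Hence their distinct entries remain distinct in $M$, and their projections form a set $\mathcal F$ of load less than $1/8$.

Take the preimage of a maximal $\epsilon_0$--separated set in the unit tangent bundle of $M$. For each of its vectors form the smaller sector with radii $[D-2,D-1]$ and angle $1/4$. If $\epsilon_0$ is a small absolute constant, every sector contains one of these. Let $S_1,\dots,S_n$ be the projections of those lying in $\Omega$. Then $m(S_i)\ge D^2/C$, and no point lies in more than $Ce^{2D}$ of them. Lemma~\ref{lem:select} applies, and we let $P$ be the preimage of the resulting set.
\end{proof}

\begin{lemma}\label{lem:cover}
Every point of $P$ is joined by bars to at least two other points of $P$. Every point of $\HH$ is within $D-1$ of a tube or within $D$ of $P$.
\end{lemma}

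\begin{proof}
Let $x$ be at distance at least $D-1$ from all tubes. If no tube is within $3D$ of $x$, then $B(x,D)\subset\Omega$, and we take any two disjoint sectors at $x$. Otherwise exactly one tube $T$ is within $3D$ of $x$. Take two disjoint sectors whose directions all make an angle less than $\pi/2$ with the gradient of $d(\,\cdot\,,T)$. By (1) and (2) of Lemma~\ref{lem:trig}, their points are at distance at least $2D-C$ from $T$, and so lie in $\Omega$. By convexity, $d(\,\cdot\,,T)$ increases along the segments from $x$ to these points, so the segments are bars if $x\in\Omega$. In either case both sectors meet $P$, which proves both assertions.
\end{proof}

\subsection{The trees}

The bars with end-points in $P$ project to the edges of a finite graph on $P/\Gamma$. It has no loops or multiple edges, and all degrees are at least two. In each component choose an oriented cycle. Define the successor of a vertex to be the next vertex of the cycle if it lies on the cycle, and otherwise a neighbour which is closer to the cycle in the graph. This lifts to an equivariant map $p\mapsto p^+$ of $P$ with $p^{++}\ne p$.

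Call two points of $P$ equivalent if their forward orbits meet. Each equivalence class determines a \emph{tree}, the union of the bars $[p,p^+]$ with $p$ in the class. Its marked points are the sample points of these bars. Bars of different trees have distinct end-points, so by Proposition~\ref{pro:P}(3), \emph{marked points from pairwise different trees never form a forbidden tuple}.

\begin{lemma}\label{lem:visual}
The forward orbits in a tree $\tau$ converge to a common point $u_\tau\in S^2_\infty$. If $\tau$ is a tree or a tube, $h\geq0$ and $d(x,\tau)\ge h-1$, then
\[
|\kappa_x(z)-\kappa_x(u_\tau)|\le D^4e^{-h}\qquad\text{for all }z\in\tau.
\]
\end{lemma}

\begin{proof}
Since $1-|\kappa_x(z)|\le Ce^{-h}$, it suffices to bound the angle at $x$ between $z$ and $u_\tau$ by $CD^3e^{-h}$. For a tube, this follows from Lemma~\ref{lem:trig}(2).

Let $p_0,p_1,\dots$ be a forward orbit and $\alpha=D^{-3}$. We claim that for $k>i$ the angle at $p_i$ between $p_{i+1}$ and $p_k$ is at most $\alpha/3$. This is trivial for $k=i+1$. For larger $k$, induction on $k-i$ shows that the angle at $p_{i+1}$ between $p_i$ and $p_k$ is at least $2\alpha/3$. By Lemma~\ref{lem:trig}, the segment $[p_{i+1},p_k]$ is then at distance at least $D/2-6\log D-C$ from $p_i$, and subtends an angle less than $\alpha/3$ there. This proves the claim. The same argument applies backwards, so for $0<j<k$ the angle at $p_j$ between $p_0$ and $p_k$ is at least $\alpha/3$.

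It follows that $d(p_0,p_{j+1})\ge d(p_0,p_j)+D/4$. The bars therefore subtend summable angles at $p_0$, and the orbit converges to a point $u_\tau$. By Lemma~\ref{lem:trig}(2), each $p_j$ with $0<j<k$ is within $a=\log(CD^3)$ of $[p_0,p_k]$. By convexity, so is the whole path from $p_0$ to $p_k$. The nearest point projection of this path covers $[p_0,p_k]$. Hence this segment, and in the limit the ray $[p_0,u_\tau)$, lies within $a$ of $\tau$. So the ray subtends an angle at most $CD^3e^{-h}$ at $x$, while $[p_0,p_1]$ subtends at most $Ce^{-h}$. Every $z\in\tau$ lies on such a bar $[p_0,p_1]$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:load}}

Types (F1), (F2) and (F4) are symmetric in their entries. Type (F3) becomes invariant under isometries if we disregard $\Omega$. In each case it therefore suffices to fix the first entry.

The directions $\xi_i$ of a sliver of radius $h$ satisfy $\delta(\xi)\le CD^5e^{-h}$. For fixed $z_0$ and centre $x$, Lemma~\ref{lem:sphere}(1) gives
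\begin{equation}\label{eq:twice}
\int_{\text{slivers}}\delta(\xi)\,d\xi_1\,d\xi_2\,d\xi_3\preceq e^{-2h}.
\end{equation}
Here one factor $e^{-h}$ comes from the integrand and one from the domain. By Lemma~\ref{lem:BP} and the area formula, the slivers with first entry $z_0$ and radius at most $r$ have $m^3$--measure
\begin{equation}\label{eq:slivers}
\preceq e^{-6D}\int_0^re^{-2h}\sinh^8h\,dh\preceq e^{6(r-D)}.
\end{equation}

\emph{Type (F1).} Slivers of radius at most $D-b$ contribute $\preceq e^{-6b}$. If two directions are within $e^{-b}$ of each other, then Lemma~\ref{lem:sphere}(2) improves \eqref{eq:twice} by the factor $e^{-b/2}$. So these slivers contribute $\preceq e^{-b/2}$.

\emph{Type (F3).} By \eqref{eq:slivers}, the round slivers have measure $\preceq1$, and apart from a null set they have unique centres. Use polar coordinates about the centre for the $j$ further points. Each radial integral is $\preceq e^{22b}$. The four directions in question satisfy $\delta\le2t$, so by Lemma~\ref{lem:sphere}(1) the angular integral is at most $Cte^{3b}$. The total is $\preceq e^{91b}t$.

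For the other two types, the tube $T$ is within $3D$ of the first entry $z\in\Omega$, and so is determined by $z$. Let $y$ be the midpoint of the shortest segment from $z$ to $T$. Seen from $y$, the point $z$ and the tube are at distance at least $D-b/2$ in almost opposite directions. By Lemma~\ref{lem:trig}(3), any point within $r$ of both lies in $B(y,r-D+b)$.

\emph{Type (F2).} The centre lies in $B(y,12b)$. By Lemma~\ref{lem:BP} and \eqref{eq:twice}, the measure is $\preceq e^{-6D}e^{24b}e^{4D}$.

\emph{Type (F4).} Here $d(x,y)\le b$, so $|\Delta_y(u_T,z_1,z_2,z_3)|\le e^{4b}t$ by \eqref{eq:base}. We have $d(y,z_i)\le D+b$. Also $d(y,z_i)\ge D-b$, because $d(y,T)\le D$ and $z_i\in\Omega$. In polar coordinates about $y$, the radial integrals for $z_2$ and $z_3$ are each $\preceq e^{2b}$. The angular integral is at most $Ce^{4b}t$ by Lemma~\ref{lem:sphere}(1) with $\theta=1$. The total is $\preceq e^{8b}t$.

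Since $t=e^{-500b}$, all four bounds are $\preceq e^{-b/2}$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Take the tubes and the trees as sites, and start with $f_v=\log\cosh d(\,\cdot\,,v)$. Let $h(x)$ be the distance from $x$ to the nearest marked point. Then $h(x)\le D$ by Lemma~\ref{lem:cover}, and every site is at distance at least $h(x)-1$ from $x$. By Lemma~\ref{lem:visual},
\begin{equation}\label{eq:error}
|\nabla f_v(x)+\kappa_x(u_v)|=|\kappa_x(v)-\kappa_x(u_v)|\le D^4e^{-h(x)}\qquad\text{for all $x$ and $v$}.
\end{equation}
At a junction we thus have $J=\Delta_x(v_0,\dots,v_3)$, and replacing any of the $v_i$ by their ends changes this number by at most $CD^4e^{-h(x)}$.

At most one site of a junction is a tube. If there is one, say the site of $v_0$, then $h(x)\ge D-b/2$, and the absence of (F4) gives $|\Delta_x(u_{v_0},v_1,v_2,v_3)|>t$. So the junction is $e^{-D}$--good. A junction of four trees is also $e^{-D}$--good unless its marked points form a sliver with centre $x$. In that case the sliver is round, by the absence of (F1), and we call the junction and its set of four sites \emph{bad}.

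For a set $Q$ of four sites, write $|\Delta_y(Q)|$ for the value of $|\Delta_y|$ on their ends. Let $x$ be a bad junction with sites $Q=\{\tau_0,\dots,\tau_3\}$. Then
\begin{equation}\label{eq:bad}
|\Delta_x(Q)|\le2D^5e^{b-D}\le e^{2b-D}.
\end{equation}
Put $\eta=e^{14b-D}$, and let $F_i$ be the minimum of $f_v$ over the marked points of $\tau_i$. We make three claims.

\smallskip
\noindent\textbf{Claim 1.} \emph{Every point within $D+1$ of all four sites of $Q$ lies in $B(x,4b)$.}

Seen from $x$, the trees $\tau_0$ and $\tau_1$ are at distance at least $D-b-1$. By roundness and Lemma~\ref{lem:visual}, they are separated by an angle at least $e^{-b}/2$. Lemma~\ref{lem:trig}(3) gives the bound $3b+C$.

\smallskip
\noindent\textbf{Claim 2.} \emph{Let $d(x,y)\le10b$, and let $Q'\ne Q$ be a set of four sites, each with a marked point within $D+1$ of $y$. Then $|\Delta_y(Q')|\ge e^{-41b}t$.}

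By the absence of (F2), all sites of $Q'$ are trees. For each site in $Q'\setminus Q$ take the given marked point; its distance from $x$ lies in $[D-b,D+11b]$. For each site in $Q'\cap Q$ take its point in the sliver. By the absence of (F3), these four points have $|\Delta_x|>t$. So $|\Delta_x(Q')|\ge t/2$ by \eqref{eq:error}, and the claim follows from \eqref{eq:base}.

\smallskip
\noindent\textbf{Claim 3.} \emph{If $y\in B(x,4b)$ and $F_1(y)=F_2(y)=F_3(y)$, then $|F_0(y)-F_1(y)|<\eta$.}

Let $U_i=x+\kappa_x(u_{\tau_i})$ and $\ell_i=-\langle\,\cdot\,,U_i\rangle$. On $B(x,4b)$ we have $h\ge D-5b$. So by \eqref{eq:error}, the function $F_i-\log\ell_i$ is Lipschitz there with constant $D^4e^{5b-D}$. Its value at $x$ is $\log\cosh h(x)$ for every $i$. Hence
\begin{equation}\label{eq:ratio}
F_i(y)-F_1(y)=\log\frac{\ell_i(y)}{\ell_1(y)}+O(e^{6b-D}).
\end{equation}
In particular, $\ell_i(y)/\ell_1(y)=1+O(e^{6b-D})$ for $i=2,3$.

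The unit vectors $\kappa_x(u_{\tau_i})$, $i=1,2,3$, span a triangle of area at least $e^{-3b}/C$. Projecting $\kappa_x(u_{\tau_0})$ orthogonally to its plane and using \eqref{eq:bad}, we obtain
\[
U_0=\sum_{i=1}^3\lambda_iU_i+w,\qquad\sum_{i=1}^3\lambda_i=1,\qquad|\lambda_i|\le Ce^{3b},\qquad|w|\le Ce^{5b-D},
\]
where $w\in T_x\HH$. Since $|\langle y,w\rangle|\le e^{4b}|w|$ and $\ell_1(y)\ge e^{-4b}$, this gives $\ell_0(y)/\ell_1(y)=1+O(e^{13b-D})$. The claim follows from \eqref{eq:ratio}.

\smallskip
We now remove the bad junctions. By Claim 1, the stabiliser of a bad set $Q$ preserves a non-empty bounded subset of $\HH$, and so is trivial. We can thus choose, equivariantly, a bad junction $x_Q$ and an ordering of the sites for each bad set $Q$. By Claim 2 and \eqref{eq:bad}, the points $x_Q$ are more than $10b$ apart.

Let $\chi_Q$ be a fixed smooth function of the distance to $x_Q$, with values in $[0,1]$ and gradient at most $1$, which equals $1$ on $B(x_Q,4b)$ and is supported in the interior of $B(x_Q,5b)$. Define
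\[
g_v=f_v+\eta\sum_Q\chi_Q,
\]
where the sum is over the bad sets whose first site $\tau_0$ is the site of $v$. The supports are disjoint, so $g_v-f_v$ and its gradient are bounded by $\eta$.

Consider a junction $y$ of the functions $g_v$, with set of sites $Q'$. Its marked points are within $D+1$ of $y$. If $y$ lies in none of the balls $B(x_Q,5b)$, then it is a junction of the $f_v$, with the same gradients. It is not bad, by Claim 1, and so it is $e^{-D}$--good.

Suppose instead that $y\in B(x_Q,5b)$. If $Q'=Q$, then $y\in B(x_Q,4b)$ by Claim 1, and so
\[
F_0(y)+\eta=F_1(y)=F_2(y)=F_3(y),
\]
contrary to Claim 3. Hence $Q'\ne Q$, and Claim 2 gives $|\Delta_y(Q')|\ge e^{-541b}$. As $h(y)\ge D-6b$, it follows from \eqref{eq:error} that the determinant $J$ of the $g_v$ differs from the value of $\Delta_y$ on the four ends by at most
\[
C\big(\eta+D^4e^{6b-D}\big)\le Ce^{-986b}.
\]
So this junction is also $e^{-D}$--good.

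Proposition~\ref{pro:spin} now applies to the functions $g_v$ with $c=e^{-D}$. Since $D$ does not depend on $M$, neither do $R$ and the resulting angle bound $\theta_0$.\qed

\subsection{Proof of Corollary~\ref{cor}}

If the systole is at least $R$, then only the identity moves a point less than $R$. In a tower as in (1) the systole tends to infinity, since only finitely many conjugacy classes have translation length below a given bound.

For (2) we use the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. It provides $\epsilon>0$ with the following property: if $\Gamma<PSL_2(\CC)$ is an arithmetic lattice with invariant trace field $k$, then the elements moving a given point of $\HH$ at most $\epsilon[k:\mathbb Q]$ generate a virtually nilpotent group. In our case such a group is cyclic, so $R$ is a Margulis number once $[k:\mathbb Q]\ge R/\epsilon$.\qed

\subsection{Proof of Theorem~\ref{thm:app}}

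Add the ideal vertices to the complex $\widetilde N$ of Section~\ref{sec:spin}. No non-trivial element of $\Gamma$ preserves a simplex of positive dimension, since the axis ending at an ideal vertex is disjoint from $\widetilde N$. Subdivide barycentrically three times. At each step choose an equivariant simplicial map to the previous complex which sends the barycentre of each simplex to one of its vertices. At the last step choose the ideal vertex whenever the simplex has one. For such a map, each tetrahedron is the image of exactly one tetrahedron of the subdivision, with the same orientation, and all others are collapsed.

The composite map labels each vertex of the subdivision equivariantly with a point of $S^2_\infty$. The closed stars of the ideal vertices are disjoint, and the labels are constant on each. Modulo $\Gamma$, replace each star by a triangulated solid torus about the corresponding component of $L$, so as to obtain a simplicial triangulation of $M$. Its edges are essential. In the universal cover, give each new vertex the label of the star it replaces. The labels now span each tetrahedron of the spun triangulation exactly once, positively, and every other tetrahedron has a repeated label.

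The signed volume of an ideal tetrahedron, defined to be zero if two vertices coincide, is continuous in each vertex separately. No tetrahedron has two vertices in the same orbit. We can therefore move the labels equivariantly, one orbit at a time, so that adjacent vertices have different labels and the sum of the absolute volumes changes by less than $\varepsilon$. The cross-ratios of the labels then form a solution $Z$ whose holonomy is that of $M$, as in \cite[\S5.2]{LTY}. The volume of a solution equals the volume of its holonomy \cite[Lemma 4.6]{LTY}, so $\vol(Z)=\vol(M)$.\qed

\begin{thebibliography}{99}

\bibitem{Br} W. Breslin, \emph{Thick triangulations of hyperbolic $n$-manifolds}, Pacific J. Math. 241 (2009), 215--225.

\bibitem{CDEFT} S.-W. Cheng, T. K. Dey, H. Edelsbrunner, M. A. Facello and S.-H. Teng, \emph{Sliver exudation}, J. ACM 47 (2000), 883--904.

\bibitem{DCELU} M. D'Achille, N. Curien, N. Enriquez, R. Lyons and M. \"Unel, \emph{Ideal Poisson--Voronoi tessellations on hyperbolic spaces}, arXiv preprint (2023).

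\bibitem{EP} D. B. A. Epstein and R. C. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. 27 (1988), 67--80.

\bibitem{ES} P. Erd\H{o}s and J. Spencer, \emph{Lopsided Lov\'asz local lemma and Latin transversals}, Discrete Appl. Math. 30 (1991), 151--154.

\bibitem{FHR} M. Fr\k{a}czyk, S. Hurtado and J. Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv preprint (2022).

\bibitem{FPS} D. Futer, J. S. Purcell and S. Schleimer, \emph{Hyperbolic manifolds without positive spun triangulations}, arXiv:2607.08473.

\bibitem{Ge} H. Ge, \emph{Geometric ideal triangulations of hyperbolic $3$-manifolds}, arXiv:2609.27635.

\bibitem{HIKMOT} N. Hoffman, K. Ichihara, M. Kashiwagi, H. Masai, S. Oishi and A. Takayasu, \emph{Verified computations for hyperbolic $3$-manifolds}, Exp. Math. 25 (2016), 66--78.

\bibitem{LST} F. Luo, S. Schleimer and S. Tillmann, \emph{Geodesic ideal triangulations exist virtually}, Proc. Amer. Math. Soc. 136 (2008), 2625--2630.

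\bibitem{LTY} F. Luo, S. Tillmann and T. Yang, \emph{Thurston's spinning construction and solutions to the hyperbolic gluing equations for closed hyperbolic $3$-manifolds}, Proc. Amer. Math. Soc. 141 (2013), 335--350. Numbering as in arXiv:1004.2992.

\bibitem{MT} R. A. Moser and G. Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM 57 (2010), Article 11.

\bibitem{SW} R. Schneider and W. Weil, \emph{Stochastic and Integral Geometry}, Springer, 2008.

\bibitem{Th1} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1978--1980.

\bibitem{Th2} W. P. Thurston, \emph{Hyperbolic structures on $3$-manifolds I: Deformation of acylindrical manifolds}, Ann. of Math. 124 (1986), 203--246.

\end{thebibliography}

\end{document}
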